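# The endpoint of Błocki's conjecture and sharp Sobolev regularity of $m$-subharmonic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $2\le m<n$. We prove that every $m$-subharmonic function on an $n$-dimensional Hermitian manifold lies locally in weak $L^{nm/(n-m)}$, and that its gradient lies locally in weak $L^2$. We also determine its optimal order of differentiability in $L^q$ for $1<q<nm/(n-m)$. As consequences we obtain the volume–capacity inequality and the Sobolev inequality for the complex Hessian operator at their critical exponents.

## 1. Introduction

Throughout, $2\le m<n$, $dd^c=i\partial\bar\partial$, $\beta=dd^c|z|^2$, and
$$a=\frac{2(n-m)}m,\qquad P=\frac{2n}{a}=\frac{nm}{n-m},\qquad Q=\frac{2n-2}{a}=\frac{m(n-1)}{n-m}.$$
Thus $2\le m<Q<P$.

Let $(X,\omega)$ be a Hermitian manifold of dimension $n$ and $\chi$ a smooth real $(1,1)$-form. A smooth function $u$ is *$(\chi,\omega,m)$-subharmonic* if $(\chi+dd^cu)^k\wedge\omega^{n-k}\ge0$ for $1\le k\le m$. For nonsmooth functions we use the definition of [GN18, KN25]. We need only that such functions are locally integrable and are locally decreasing limits of smooth ones [GN18]. When $\chi=0$ we say that $u$ is *$m$-sh*. Two model examples in $\mathbb C^n$ are $-|z|^{-a}$ and $\log|z_1|$.

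### Previous results

**Integrability.** Błocki [Bł05] proved that $m$-sh functions in $\mathbb C^n$ lie in $L^p_{\rm loc}$ for $p<n/(n-m)$, and conjectured this for all $p<P$. Dinew–Kołodziej [DK14] and Åhag–Czyż [ÅC20] proved the conjecture for special classes of functions. Fang [Fa25] obtained Błocki's range on compact Hermitian manifolds; see also [KN25]. Recently Pang, Sun, Wang and Zhou [PSWZ26] proved the conjecture, on all Hermitian manifolds. Their argument uses a subcritical $L^\infty$ estimate and loses a power of a logarithm, so it does not reach $p=P$.

**Derivatives.** Subharmonic functions $u\le-1$ satisfy $|\nabla u|^2|u|^{-1-\varepsilon}\in L^1_{\rm loc}$. Together with [PSWZ26] and Hölder's inequality, this gives $\nabla u\in L^q_{\rm loc}$ for $q<2P/(P+1)$. I know of no better range for general $m$-sh functions.

**Capacity.** The inequality $\operatorname{Vol}\le C\operatorname{cap}_m^{\,p}$ is known for $p<n/(n-m)$ [DK14, KN16]. Åhag and Czyż [ÅC24] refined it in $\mathbb C^n$, with a logarithmic loss. For subcritical Sobolev inequalities and their relation to capacity, see [ÅC20, WZ22].

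### New results

Put $\alpha(q)=\min\{2/q,\ 2n/q-a\}$. The two expressions agree at $q=Q$.

**Theorem A.** *Let $K\subset W\subset X$, with $K$ compact and $W$ open. Let $u$ be $(\chi,\omega,m)$-subharmonic on $W$ with $\|u\|_{L^1(W)}\le1$. The following hold with constants independent of $u$.*

1. *$\operatorname{Vol}(K\cap\{|u|>t\})\le Ct^{-nm/(n-m)}$ for all $t>0$.*
2. *$\operatorname{Vol}(K\cap\{|\nabla u|>t\})\le Ct^{-2}$ for all $t>0$. In particular $u\in W^{1,q}_{\rm loc}$ for all $q<2$.*
3. *If $K$ lies in a coordinate chart, $1<q<P$ and $q\ne Q$, then for small $h$*
$$\|u(\cdot+h)+u(\cdot-h)-2u\|_{L^q(K)}\le C_q|h|^{\alpha(q)}.$$
*That is, $u$ lies locally in the Besov space $B^{\alpha(q)}_{q,\infty}$. For $q=Q$ the estimate holds with every smaller exponent.*

No exponent can be improved. The function $-|z|^{-a}$ attains the rate in (1) and the rate $2n/q-a$ in (3). The function $\log|z_1|$ attains the rate in (2) and the rate $2/q$ in (3). We do not decide whether the exponent $\alpha(Q)$ itself is allowed at $q=Q$.

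For a Borel set $E$ in a coordinate domain $\Omega$, let
$$c_m(E,\Omega)=\sup\Big\{\int_E(dd^cv)^m\wedge\omega^{n-m}:\ v\text{ is $m$-sh on }\Omega,\ -1\le v\le0\Big\}.$$
On compact $X$, define $\operatorname{cap}_m(E)$ in the same way, using $(\omega+dd^cv)^m\wedge\omega^{n-m}$ and $(\omega,\omega,m)$-subharmonic $v$.

**Theorem B.** *On a compact Hermitian manifold, every Borel set satisfies*
$$\operatorname{Vol}(E)\le C\operatorname{cap}_m(E)^{n/(n-m)}.$$
*On a bounded domain $\Omega\subset(\mathbb C^n,\beta)$ one has $|E|\le C_{n,m}\,c_m(E,\Omega)^{n/(n-m)}$.*

**Corollary C.** *Let $\Omega\subset(\mathbb C^n,\beta)$ be a bounded domain. Let $u\in C(\overline\Omega)$ be $m$-sh and vanish on $\partial\Omega$, and put $\nu=(dd^cu)^m\wedge\beta^{n-m}$.*

1. *With $p^*=n(m+1)/(n-m)$, one has $\|u\|_{L^{p^*}}^{m+1}\le C_{n,m}\int_\Omega(-u)\,d\nu$. The same holds for the stronger Lorentz norm $L^{p^*,m+1}$.*
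2. *If $\nu=f\,dx$, then $\|u\|_\infty\le C_{n,m}\|f\|_{L^{n/m,1/m}}^{1/m}$.*

To my knowledge these results are new even in $\mathbb C^n$. The proofs do not use [PSWZ26].

### Method

We start from the key idea of Kołodziej and Nguyen [KN25, Theorem 4.1]. They integrate a singular potential against a Hessian measure and lower the order of that measure one step at a time by integration by parts, with torsion contributing lower-order terms. Their measure comes from a bounded function, and the outcome is $\operatorname{cap}_m\{u<-t\}\le C/t$.

We run this induction on the mollifications of the singular function itself. Boundedness is replaced by a dichotomy: at each scale, either $u$ grows no faster than a plurisubharmonic function, or its mollification carries a definite Hessian mass. This is in the spirit of Labutin's potential estimates in the real case [La02]. It gives all the estimates up to a factor $r^{-\varepsilon}$ at scale $r$ (§3). Sections 4–6 remove that factor.

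## 2. Preliminaries

### The cones

Let $\sigma_k(A)$ be the $k$-th elementary symmetric function of the eigenvalues of a Hermitian matrix $A$, and $|A|$ its Hilbert–Schmidt norm. Put $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$. We use the following standard facts [Gå59, Bł05].

- The closure $\overline\Gamma_k=\{\sigma_1,\dots,\sigma_k\ge0\}$ is a convex cone containing all $A\ge0$, and $\sigma_k^{1/k}$ is concave on it.
- The wedge product of $k$ forms in $\overline\Gamma_k$ with $\omega^{n-k}$ is nonnegative (Gårding's inequality).
- Deleting the $i$-th entry of an eigenvalue vector $\lambda\in\overline\Gamma_k$ gives a vector $(\lambda|i)\in\overline\Gamma_{k-1}$.

**Lemma 2.1.** *Let $k\ge2$ and $A\in\overline\Gamma_k$.*

(a) *We have $|A|\le\operatorname{tr}A$. For $j<k$ and distinct indices, $|\lambda_{i_1}\cdots\lambda_{i_j}|\le C\sigma_j(A)$.*

(b) *If $\sigma_k(A)=0$ and $B,\,A-B\in\overline\Gamma_k$, then either $B$ is a nonnegative multiple of $A$, or both $A\ge0$ and $B\ge0$.*

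Part (b) is a case of Renegar's description of the faces of derivative cones [Re06].

*Proof.* (a) First, $(\operatorname{tr}A)^2-|A|^2=2\sigma_2(A)\ge0$. Next, for $\lambda\in\overline\Gamma_{j+1}$ the numbers $\sigma_j(\lambda|i)$ are nonnegative and sum to $(n-j)\sigma_j(\lambda)$. Hence
$$|\lambda_i|\,\sigma_{j-1}(\lambda|i)=|\sigma_j(\lambda)-\sigma_j(\lambda|i)|\le n\sigma_j(\lambda).$$
Now induct on $j$.

(b) Suppose $B$ is not a nonnegative multiple of $A$. Then $A$ and $B$ span a plane $\Pi$. The set $\Sigma=\Pi\cap\overline\Gamma_k$ is a sector containing no line. Since $A\pm B\in\Sigma$, the point $A$ is interior to $\Sigma$. By concavity $\sigma_k$ vanishes on $\Sigma$, hence on $\Pi$.

Let $Y$ lie on a boundary ray of $\Sigma$. If $\sigma_{k-1}(Y)>0$, then $\sigma_j(Y)>0$ for all $j<k$ by Maclaurin's inequality, and $Y$ would be interior to $\Sigma$. So $\sigma_{k-1}(Y)=\sigma_k(Y)=0$. The polynomial $\det(Y+t\,\mathrm{Id})$ has only real roots, so by Rolle's theorem $\sigma_j(Y)=0$ for all $j\ge k-1$. Thus all $\sigma_j(Y)\ge0$, which means $Y\ge0$. Therefore every element of $\Sigma$ is nonnegative. ∎

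### The local setting

Call a metric $\omega$ on $\overline B_1\subset\mathbb C^n$ *admissible* if its matrix $g$ satisfies $\|g-\mathrm{Id}\|_{C^2}\le\tau$. Here $\tau=\tau(n,m)$ is a small constant, subject to finitely many conditions below. Rescaling a subball to $B_1$ preserves admissibility.

In §§2–6, metrics are admissible and functions are smooth. Constants $c,C>0$ depend only on $n$, $m$ and any exponents in the statement being proved.

Put $Hu=g^{-1/2}(u_{j\bar k})g^{-1/2}$ and $S_k(u)=\sigma_k(Hu)$. If $u$ is $2$-sh and $\tau$ is small, Lemma 2.1(a) gives
$$|(u_{j\bar k})|\le\tfrac65\sum_j u_{j\bar j}.\tag{2.1}$$
Define
$$\mu=\sum_ju_{j\bar j}\,dx,\qquad \Theta(x,r)=r^{2-2n}\mu(B(x,r)),\qquad\theta(x,r)=r^a\,\Theta(x,r).$$
We freely use that $\Theta(x,r)\le(R/r)^{2n-2}\Theta(y,R)$ when $B(x,r)\subset B(y,R)$. Theorem A will follow from the next estimate.

**Theorem 2.2.** *Let $u$ be $m$-sh on $B_1$ with $\mu(B_1)\le1$. For $1\le q<\infty$, $q\ne Q$, and $r\le1/64$,*
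$$\|\Theta(\cdot,r)\|_{L^q(B_{1/8})}\le C_q\,r^{\alpha(q)}.$$

Fix a smooth radial probability density $J$, positive on $B_1$ and zero elsewhere. Put $J_r=r^{-2n}J(\cdot/r)$ and $u_r=u*J_r$. By Newton's theorem, $J_{1/2}-J_1$ is the Laplacian of a smooth function supported in $\overline B_1$. Hence
$$|D^l(u_{r/2}-u_r)(x)|\le C_l\,r^{-l}\,\Theta(x,r).\tag{2.2}$$

We use the classical comparison principle for $S_m$. We also use that for smooth $f>0$ on $\overline B_1$ there is an $m$-sh function $\phi\in C^\infty(\overline B_1)$ with $S_m(\phi)=f$ and $\phi|_{\partial B_1}=0$. This is [CP22, Theorem 1.1], whose hypothesis holds because a large multiple of $|z|^2-1$ is a subsolution.

**Lemma 2.3 (lowering the order).** *If $v$ is $m$-sh, $1\le k\le m$ and $\zeta\in C_c^\infty(B_1)$, then*
$$\Big|\int\zeta\,(dd^cv)^k\wedge\omega^{n-k}\Big|\le C\int|v|\,\big(|\zeta|+|D\zeta|+|D^2\zeta|\big)\,S_{k-1}(v).$$
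*Consequently $\int_{B(x,t)}S_k(v)\le Ct^{2n-2k}\sup_{B(x,2t)}|v|^k$ whenever $B(x,2t)\subset B_1$.*

*Proof.* The integral on the left equals $\int v\,(dd^cv)^{k-1}\wedge dd^c(\zeta\omega^{n-k})$. By Lemma 2.1(a), the coefficients of $(dd^cv)^{k-1}$ are bounded by $CS_{k-1}(v)$. Iterating with $k$ cutoff functions gives the second claim. ∎

**Lemma 2.4 (barriers).** *Let $\gamma=\frac12\min(a,1)$, $x\in B_1$ and $0\le\rho\le1$. Put $t=(|z-x|_x^2+\rho^2)^{1/2}$, where $|\cdot|_x$ is the norm of $\omega(x)$. On $\overline B_1\cap\{t>0\}$ the following hold.*

(a) *The function $G_{x,\rho}=-t^{-a}-t^{\gamma-a}$ is $m$-sh and $S_m(G_{x,\rho})\ge c$. On $B(x,\rho)$ we have $S_m(G_{x,\rho})\ge c\rho^{-2n}$.*

(b) *For $\rho=0$, the function $G_x^+=-t^{-a}+\frac14t^{\gamma-a}$ is comparable to $-t^{-a}$, and $HG_x^+\notin\overline\Gamma_m$.*

*Proof.* Let $M_b$ be the complex Hessian of $-t^{-b}$ relative to the constant metric $\omega(x)$. Its eigenvalues are
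$$\tfrac b2\,t^{-b-2}\Big(1,\dots,1,\ 1-(1+\tfrac b2)\,|z-x|_x^2/t^2\Big).$$
The vector $(1,\dots,1,y)$ lies in $\Gamma_m$ exactly when $y>-a/2$. So $M_a\in\overline\Gamma_m$, and $\sigma_m(M_a)=0$ if $\rho=0$. Since $m(a+2)=2n$, we also get $\sigma_m(M_a)\ge c\rho^{-2n}$ on $B(x,\rho)$. The matrices $t^{a-\gamma+2}M_{a-\gamma}$ stay in a compact subset of $\Gamma_m$.

Replacing $\omega(x)$ by $\omega(z)$ causes an error of size at most $C\tau t^{-a-1}\le C\tau t^{\gamma-a-2}$. So for small $\tau$ we have $HG_{x,\rho}=M_a+E$ and $HG_x^+=M_a-E'$, with $E,E'\in\Gamma_m$ and $\sigma_m(E)\ge c$. Both claims follow, since also $t^\gamma<2$. ∎

**Lemma 2.5.** *Let $u$ be $m$-sh, and let all balls below lie in $B_1$.*

(a) *If $u\le0$ on $B(x,4r)$, then $\Theta(x,r)\le C\operatorname{avg}_{B(x,2r)}|u|\le C\inf_{B(x,r)}|u|$.*

(b) *If $u\le0$ on $B(x,4R)$ and $r\le R$, then $r^a\operatorname{avg}_{B(x,2r)}|u|\le CR^a\operatorname{avg}_{B(x,2R)}|u|$.*

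(c) *There is a pluriharmonic $h$ on $B(x,R/2)$ with $u-h\le0$ and $\operatorname{avg}_{B(x,R/2)}|u-h|\le C\Theta(x,R)$.*

(d) *$\theta(x,r)\le C\theta(x,R)$ for $r\le R$.*

*Proof.* (a) For the first inequality, test $\mu$ against a cutoff function. The second is the weak Harnack inequality [GT, Theorem 8.18] for the operator $S_1$, whose coefficients are Lipschitz.

(b) Rescale so that $x=0$ and $R=1/4$. Put $A=\inf_{B_r}|u|$; by (a) we may assume $A>0$. For small $c$, Lemma 2.4(b) and the maximum principle give
$$u\le cAr^a\big(G_0^+-\min\nolimits_{\partial B_{1/2}}G_0^+\big)\quad\text{on }B_{1/2}\setminus B_r.$$
Hence $u\le-cAr^a$ on a ball of fixed radius, and $Ar^a\le C\int_{B_{1/2}}|u|$. Now apply (a).

(c) Normalize so that $B(x,R)=B_1$ and $\mu(B_1)=1$. Let $v\le0$ be the Newtonian potential of $\Delta u|_{B_1}$, so that $\|v\|_{L^1(B_1)}\le C$. The closed form $dd^c(u-v)$ has harmonic coefficients, which by (2.1) are uniformly bounded as distributions. They therefore satisfy uniform interior $C^l$ bounds. By the $dd^c$-lemma, this form equals $dd^cw$ with $|w|\le C_1$ on $B_{1/2}$. Take $h=u-v-w+C_1$.

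(d) For $r\le R/8$, apply (a) and (b) to $u-h$. For larger $r$ the claim is trivial. ∎

## 3. The Hessian mass of mollifications

Until Proposition 3.4 the metric is $\beta$, so mollification preserves $k$-subharmonicity.

**Lemma 3.1 (growth forces mass).** *Let $2\le k\le m$ and $0<\lambda\le1/8$. There is $\delta>0$ with the following property. If $u$ is $k$-sh on $B(y,s)$ and*
$$\Theta(y,\lambda s)>4^n\,\Theta(y,s),\tag{3.1}$$
*then $\int_{B(y,s/8)}S_k(u_{s/2})\ge\delta\,s^{2n-2k}\,\Theta(y,s)^k$.*

*Proof.* Normalize so that $B(y,s)=B_1$ and $\mu(B_1)=1$. Suppose that a sequence of such functions satisfies (3.1) while the integrals tend to $0$. By (2.1), a subsequence of their complex Hessians converges weakly on $B_1$ to a closed $\overline\Gamma_k$-valued measure $T$. Its trace $\mu_T$ has mass at most $1$. The mollified Hessians converge uniformly on $B_{1/8}$, so $A=\int J_{1/2}\,dT$ satisfies $\sigma_k(A)=0$.

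Apply Lemma 2.1(b) to $B=\int\psi\,dT$, for all continuous $\psi$ with $0\le\psi\le J_{1/2}$. There are two cases.

- If $A\ge0$, then every such $B$ is nonnegative. So $T$ is a closed positive current on $B_{1/2}$.
- Otherwise $T=A\nu$ on $B_{1/2}$ for a scalar measure $\nu$. The matrix $A$ has positive trace and a negative eigenvalue, so its rank is at least $2$. In coordinates diagonalizing $A$, closedness gives $A_{j\bar j}\,\partial_l\nu=0$ for $l\ne j$. So $\nu$ has constant density.

In both cases $t^{2-2n}\mu_T(B_t)$ is nondecreasing for $t\le1/2$; in the first case this is Lelong's monotonicity theorem. Hence $\lambda^{2-2n}\mu_T(\overline B_\lambda)\le4^{n-1}$, which contradicts (3.1) in the limit. ∎

Let $u$ be $k$-sh on $B_1$, with $k\ge 2$ and $\mu(B_1)\le1$. Given $\varepsilon>0$, choose $\lambda\le1/8$ with $\lambda^{-\varepsilon}\ge4^n$. For $s\in\{\lambda,\lambda^2,\dots\}$, let $Y_s$ be a maximal $s/4$-separated set of points $y\in B_{5/8}$ satisfying (3.1). Lemma 3.1 gives
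$$\sum_{y\in Y_s}s^{2n-2k}\,\Theta(y,s)^k\le C_\varepsilon\int_{B_{3/4}}S_k(u_{s/2}).\tag{3.2}$$

**Lemma 3.2.** *For $f\ge0$, $p>0$ and $r\le1/4$,*
$$\int_{B_{5/8}}\Theta(x,r)^pf\,dx\le C_{\varepsilon,p}\,r^{-p\varepsilon}\Big(\int_{B_{5/8}}f+\sum_{s\ge8r}\sum_{y\in Y_s}\Theta(y,s)^p\int_{B(y,s/4)}f\Big).$$

*Proof.* Fix $x\in B_{5/8}$ and choose $j$ with $\lambda^{j+1}<r\le\lambda^j$. If (3.1) fails at $x$ for all $s=\lambda^i$ with $1\le i<j$, then $\Theta(x,r)\le C4^{nj}\le Cr^{-\varepsilon}$.

Otherwise, let $s$ be the smallest of these scales at which (3.1) holds. Then $s\ge8r$, and $x\in B(y,s/4)$ for some $y\in Y_s$. Therefore
$$\Theta(x,r)\le C4^{nj}\,\Theta(x,\lambda s)\le Cr^{-\varepsilon}\,\Theta(y,s).$$
Raise these bounds to the power $p$ and integrate against $f$. ∎

**Proposition 3.3.** *Let $1\le k\le m$ and $\kappa>0$. If $u$ is $k$-sh on $B(y,s)$ and $r\le s/4$, then*
$$\int_{B(y,s/2)}S_k(u_r)\le C_\kappa\,(s/r)^\kappa\,s^{2n-2k}\,\Theta(y,s)^k.\tag{3.3}$$

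*Proof.* Normalize so that $B(y,s)=B_1$ and $\mu(B_1)=1$. By a covering argument, (3.3) for a pair $(k,\kappa)$ also gives $\int_{B_{3/4}}S_k(u_r)\le Cr^{-\kappa}$ for $r\le1/16$.

We induct on $k$. The case $k=1$ is trivial. Let $k\ge2$, and assume the result for $k-1$ and all exponents. For $k$, the estimate is trivial with $\kappa=2nk$. It therefore suffices to show that if it holds with exponent $\kappa$, then it holds with exponent $(\kappa-2)_++3\varepsilon$ for every $\varepsilon>0$.

Take $0\le\zeta\in C_c^\infty(B_{5/8})$ equal to $1$ on $B_{1/2}$. Put $F(r)=\int\zeta\,(dd^cu_r)^k\wedge\beta^{n-k}$. Integration by parts gives
$$F(r/2)-F(r)=\sum_{j=0}^{k-1}\int(u_{r/2}-u_r)\,dd^c\zeta\wedge(dd^cu_{r/2})^j\wedge(dd^cu_r)^{k-1-j}\wedge\beta^{n-k}.$$
Since $J_{r/2}\le CJ_r$, we have $CHu_r-Hu_{r/2}\in\overline\Gamma_k$. Gårding's inequality and (2.2) then yield
$$|F(r/2)-F(r)|\le C\int_{B_{5/8}}\Theta(x,r)\,S_{k-1}(u_r)\,dx.$$
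Apply Lemma 3.2 with $p=1$, then (3.3) for $(k-1,\varepsilon)$, and then (3.2) and (3.3) for $(k,\kappa)$. For $r\le1/16$ we get
$$\begin{aligned}|F(r/2)-F(r)|&\le Cr^{-2\varepsilon}\Big(1+\sum_{s\ge8r}s^2\sum_{y\in Y_s}s^{2n-2k}\Theta(y,s)^k\Big)\\&\le Cr^{-2\varepsilon}\Big(1+\sum_{s\ge8r}s^{2-\kappa}\Big)\le Cr^{-3\varepsilon-(\kappa-2)_+}.\end{aligned}$$
Since $F\le C$ on $[1/32,1/4]$, summing over dyadic scales finishes the proof. ∎

**Proposition 3.4.** *Let $\omega$ be admissible and let $u$ be $m$-sh on $B_1$. For $\varepsilon>0$ and $r\le1/4$,*
$$\int_{B_{1/2}}\Theta(x,r)^Q\,dx\le C_\varepsilon\,r^{2-\varepsilon}\,\mu(B_1)^Q.\tag{3.4}$$

*Proof.* Assume $\mu(B_1)=1$.

*The flat case.* Apply Lemma 3.2 with $k=m$, $p=Q-1$ and $f=\Theta(\cdot,r)$. By Fubini's theorem, $\int_{B_{5/8}}f\le Cr^2$ and $\int_{B(y,s/4)}f\le Cr^2s^{2n-2}\Theta(y,s)$. By the definition of $Q$,
$$s^{2n-2}\,\Theta(y,s)^Q=\big(s^{2n-2m}\,\Theta(y,s)^m\big)^{Q/m}.$$
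Since $Q\ge m$, (3.2) and Proposition 3.3 bound the sum of these terms over $Y_s$ by $Cs^{-\varepsilon}$. The integral in (3.4) is thus at most $Cr^{2-Q\varepsilon}$. As $\varepsilon$ is arbitrary, this proves (3.4) for $\omega=\beta$.

*The general case.* Consider a constant admissible metric and a closed current $T$ on $B_1$ with values in the corresponding cone. The flat case, a linear change of coordinates and mollification give
$$\int_{B_{1/4}}\Theta_T(x,\lambda)^Q\,dx\le A_\varepsilon\,\lambda^{2-\varepsilon}\,\mu_T(B_1)^Q\qquad(\lambda\le1/32),\tag{3.5}$$
with $A_\varepsilon$ independent of $\lambda$.

We claim that for each such $\lambda$ there is $s_0\in(0,1/8]$, independent of $u$ and $\omega$, such that for $s\le s_0$ and $y\in B_{3/4}$,
$$\int_{B(y,s/4)}\Theta(x,\lambda s)^Q\,dx\le2A_\varepsilon\,\lambda^{2-\varepsilon}\,s^{2n}\,\Theta(y,s)^Q.$$
If not, take counterexamples with $s\to0$, rescale them to $B_1$, and normalize their masses to $1$. Along a subsequence, the metrics converge uniformly to a constant metric and the Hessians converge weakly to a current $T$ as above. For almost every $x$ we have $\mu_T(\partial B(x,\lambda))=0$. So the functions $\Theta(\cdot,\lambda)$ converge boundedly and almost everywhere on $B_{1/4}$, which contradicts (3.5).

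Integrating the claim over $y\in B_R$, where $R\le3/4$, gives
$$\int_{B_{R-s/4}}\Theta(x,\lambda s)^Q\,dx\le CA_\varepsilon\,\lambda^{2-\varepsilon}\int_{B_R}\Theta(y,s)^Q\,dy.$$
Choose $\lambda$ with $CA_\varepsilon\le\lambda^{-\varepsilon}$ and iterate, starting from $s=s_0$ and $R=3/4$. This proves (3.4) with $2\varepsilon$ in place of $\varepsilon$. ∎

Since $aQ=2n-2$, rescaling (3.4) gives a discrete form. If $B(y,R)\subset B_1$, $r\le R/8$, and $Z\subset B(y,R/4)$ is $r$-separated, then
$$\sum_{x\in Z}\theta(x,r)^Q\le C_\varepsilon\,(R/r)^\varepsilon\,\theta(y,R)^Q.\tag{3.6}$$

## 4. Clusters of singularities

We want to replace the loss $(R/r)^\varepsilon$ in (3.6) by $(\#Z)^\varepsilon$. The next result lets us cross an arbitrarily long range of scales at bounded cost.

**Proposition 4.1.** *There are $\Lambda,c>0$, depending only on $n$ and $m$, with the following property. Let $u$ be $m$-sh on $B(y,R)\subset B_1$. Let $N\ge1$, $L\ge(2N)^\Lambda$ and $\rho\le R/L$. Suppose that $x_1,\dots,x_N$ satisfy*
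$$|x_i-y|\le R/L,\qquad|x_i-x_j|\ge L\rho\quad(i\ne j),\qquad\theta(x_i,\rho)\ge\eta>0.$$
*Then $\theta(y,R)\ge cN^{1/m}\eta$.*

*Proof.* We take $\Lambda$ large; no other constant in the proof depends on it. Put $I=1+\theta(y,R)/\eta$. By Lemma 2.5(d), $\theta(y,R)\ge c\eta$. It therefore suffices to prove $N\le CI^m$.

Subtract the function $h$ of Lemma 2.5(c), rescale $B(y,R/4)$ to $B_1$, and multiply $u$ by a constant. Keeping the same notation, we then have
$$u\le0\ \text{ on }\overline B_1,\qquad\int_{B_1}|u|\le CI,\qquad\theta(x_i,\rho)\ge1.$$
All the balls $B(x_i,\rho)$ lie in $B_{s_0/2}$, where $s_0=16/L$.

**Step 1: an auxiliary equation.** Choose a smooth $f$ supported in $\bigcup_iB(x_i,\rho)$ with $0\le f\le\rho^{-2n}$ and $\int f\ge cN$. Solve
$$S_m(\phi)=f+\varepsilon_0\ \text{ in }B_1,\qquad\phi|_{\partial B_1}=0,$$
where $\varepsilon_0=\varepsilon_0(n,m)\in(0,1)$ is fixed in Step 2. Comparison with $C\sum_iG_{x_i,\rho}$ gives
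$$0\le-\phi(z)\le C\sum_i(|z-x_i|+\rho)^{-a}.\tag{4.1}$$
If $\Lambda a\ge1$, it follows that $\phi\ge-C\rho^{-a}$ on each $B(x_i,\rho)$. On these balls $u\le-c\rho^{-a}$, by Lemma 2.5(a). Comparison on their complement then gives $\phi\ge C(u+|z|^2-1)$ throughout $B_1$. So $\int_{B_1}|\phi|\le CI$, and Lemma 2.5(b) yields
$$s^a\operatorname{avg}_{B_{3s}}|\phi|\le CI\qquad(s\le1/6).\tag{4.2}$$

**Step 2: a Harnack inequality away from the cluster.** Put $G=G_{0,0}$, and require $\varepsilon_0\le\inf S_m(G)$. Say that *$(A,s)$ holds* if $\phi\ge AG$ on $B_1\setminus B_s$. For $A\ge1$ and $s\ge s_0$, comparison shows that it suffices to check this on $\partial B_s$. By (4.1), $(CN,s_0)$ holds.

*Claim.* There are $\kappa\in(0,1/2)$, $s_1\in(0,1/6)$ and $C_1\ge2$ such that, if $(A,s)$ holds with $s_0\le s\le s_1$ and $A\ge C_1I$, then $((1-\kappa)A,2s)$ holds.

We use touching paraboloids, as in Savin [Sa07]. On $1\le|z|\le3$, with the rescaled metric, put
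$$\tilde\phi(z)=s^a\phi(sz)/A,\qquad\tilde G(z)=s^aG(sz),\qquad v=\tilde\phi-\tilde G\ge0.$$
Then $S_m(\tilde\phi)\le\varepsilon_0$. Also $H\tilde G=M+O(s^\gamma)$, where the eigenvalues of $M=M(z)$ are $(1,\dots,1,-a/2)$ times a factor comparable to $1$.

We have $\sigma_m(M)=0$ and $\sigma_j(M)\ge c$ for $j<m$. The derivative of $\sigma_m$ at $M$ is uniformly positive definite, because $\binom{n-1}{m-1}>0$ and
$$\binom{n-2}{m-1}-\frac a2\binom{n-2}{m-2}=\binom{n-2}{m-2}\frac{n-m}{m(m-1)}>0.$$

Let $\delta>0$ be a small constant, to be fixed below, and require $s_1^\gamma\le\delta$. Suppose the conclusion of the claim fails. Then $v(z_0)\le C\kappa$ at some point with $|z_0|=2$. Choose $\kappa$ so that $C\kappa\le\delta/16$.

For $p\in\overline B(z_0,1/4)$, let $w=v+\delta|z-p|^2$. Then $w(z_0)\le\delta/8$, while $w\ge9\delta/16$ on $\partial B(z_0,1)$. So $w$ attains its minimum over $\overline B(z_0,1)$ in the interior. Let $\mathcal C$ be the compact set of all such minimum points as $p$ varies. At a point $z\in\mathcal C$ we have $v\le\delta/8$, $p=z+\nabla v/(2\delta)$, $D^2w\ge0$, and
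$$H\tilde\phi=M+E+Y,\qquad|E|\le C\delta,\qquad Y=Hw\ge0.$$

Suppose that $\operatorname{tr}Y\ge K_0\delta$, and put $Y'=K_0\delta\,Y/\operatorname{tr}Y\le Y$. Taylor's formula gives
$$\sigma_m(M+E+Y')\ge(cK_0-C)\delta-CK_0^2\delta^2.$$
Fix $K_0$ large and then $\delta$ small. The right side is then at least $\delta$, and $M+E+Y'\in\Gamma_m$. Adding $Y-Y'\ge0$ gives $S_m(\tilde\phi)\ge\delta$. This is impossible once we fix $\varepsilon_0<\delta$.

Thus $\operatorname{tr}Y<K_0\delta$, and so $0\le D^2w\le C\delta$ on $\mathcal C$. The map $z\mapsto z+\nabla v/(2\delta)$ therefore has bounded Jacobian on $\mathcal C$. It maps $\mathcal C$ onto $\overline B(z_0,1/4)$, so $|\mathcal C|\ge c$ by the area formula.

For small $\delta$ we have $\tilde\phi\le\tilde G+\delta/8\le-c$ on $\mathcal C$. Now (4.2) gives $A\le CI$, which is false if $C_1$ is large. This proves the claim.

Starting from $(CN,s_0)$, apply the claim until $A<C_1I$. This takes at most $C\log(2N)$ steps. So $(C_1I,s)$ holds for some $s$ with
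$$s_0\le s\le16\,(2N)^{C-\Lambda}.$$
We choose $\Lambda$ so large that the right side is at most $s_1$, which justifies the iteration, and so that $N^{m+1}s^2\le1$.

**Step 3: the mass.** Apply Lemma 2.3 with a cutoff equal to $1$ on $B_{2s}$ and supported in $B_{3s}$. This gives
$$cN\le s^{-2}\int_{B_{3s}\setminus B_{2s}}|\phi|\,S_{m-1}(\phi)+\int_{B_{3s}}|\phi|\,S_{m-1}(\phi).\tag{4.3}$$
Since $am=2n-2m$, the second part of Lemma 2.3 shows that
$$|\phi|\le At^{-a}\ \text{ on }B(x,t/2)\quad\Longrightarrow\quad\int_{B(x,t/4)}|\phi|\,S_{m-1}(\phi)\le CA^mt^2.$$
By Step 2, the first term on the right of (4.3) is therefore at most $CI^m$.

For the second term, put $d(z)=\rho+\min_i|z-x_i|$. The set $B_{3s}\cap\{t\le d<2t\}$ is covered by $CN$ balls of radius $t/4$ centered in it. On their doubles, $|\phi|\le CNt^{-a}$ by (4.1). Summing over dyadic $t\le4s$ bounds the second term by $CN^{m+1}s^2\le C$. Hence $N\le CI^m$. ∎

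## 5. Proof of Theorem 2.2 for $q>Q$

We may assume that $r\le1/8$ is a power of $2$. Let $Z\subset B_{1/4}$ be an $r$-separated set of $N\ge1$ points with $\theta(x,r)\ge\eta>0$ on $Z$. We show that for every $\varepsilon>0$,
$$N\eta^Q\le C_\varepsilon N^{5\varepsilon},\tag{5.1}$$
with a constant independent of $r$.

Fix an integer $\ell\ge1/\varepsilon$ and put $b=8\sqrt{2n}$. Let $L$ be a power of $2$ with $b(2N)^\Lambda\le L<2b(2N)^\Lambda$. We use (3.6) with exponent $\varepsilon/(\Lambda(2\ell+2))$. Its loss is then at most $C_\varepsilon N^\varepsilon$ whenever the ratio of the two scales is at most $bL^{2\ell+2}$. In particular, (5.1) holds if $r\ge L^{-2\ell-2}$.

Otherwise, consider the scales
$$r<rL<\dots<rL^\ell<L^{-\ell-1}<\dots<L^{-1}.$$
We first make $Z$ uniform at these scales, by a standard pigeonholing. Go through the scales from finest to coarsest. At scale $t$, sort the occupied dyadic cubes of side $t$ according to the dyadic size of the number of points they contain. Keep only the class containing the most points. This does not change the counts in the surviving finer cubes.

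We obtain $Z'\subset Z$ and numbers $\nu(t)\in[1,N]$ such that each occupied $t$-cube contains between $\nu(t)$ and $2\nu(t)$ points of $Z'$. Moreover
$$\#Z'\ge N(1+\log_2N)^{-2\ell-2}\ge c_\varepsilon N^{1-\varepsilon}.$$
By the pigeonhole principle, there are $\rho\in\{r,\dots,rL^{\ell-1}\}$ and $R\in\{L^{-\ell},\dots,L^{-1}\}$ with
$$\nu(L\rho)\le N^\varepsilon\nu(\rho),\qquad\nu(R)\le N^\varepsilon\nu(R/L).\tag{5.2}$$

*From $r$ to $\rho$.* For $x\in Z'$, the $\rho$-cube containing $x$ lies in $B(x,b\rho/4)$. So (3.6) gives
$$\theta(x,b\rho)^Q\ge cN^{-\varepsilon}\nu(\rho)\,\eta^Q.$$

*From $\rho$ to $R$.* Let $y\in Z'$. Its $R/L$-cube contains at least $\nu(R/L)/(2\nu(L\rho))$ occupied $L\rho$-cubes. Hence it contains an $L\rho$-separated set of $N_1$ points of $Z'$, where $N_1\ge\max\{1,\,c\,\nu(R/L)/\nu(L\rho)\}$. Apply Proposition 4.1 to these points, with $b\rho$ and $L/b$ in place of $\rho$ and $L$. Using $Q\ge m$ and (5.2), we get
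$$\theta(y,R)^Q\ge cN_1N^{-\varepsilon}\nu(\rho)\,\eta^Q\ge cN^{-3\varepsilon}\nu(R)\,\eta^Q.$$

*From $R$ to $1$.* The set $Z'$ has an $R$-separated subset with at least $c\,\#Z'/\nu(R)$ points. Applying (3.6) to this subset gives $\#Z'\,\eta^Q\le CN^{4\varepsilon}$. This proves (5.1).

Now fix $q'\in(Q,q)$, and let $Z\subset B_{1/4}$ be any $r$-separated set. By (5.1), at most $C\eta^{-q'}$ of its points have $\theta(x,r)\ge\eta$. Also $\theta(x,r)\le C$ by Lemma 2.5(d). Summing over dyadic $\eta$ gives $\sum_{x\in Z}\theta(x,r)^q\le C$.

Averaging this over the translates of the lattice $r\mathbb Z^{2n}$ yields
$$\int_{B_{1/4}}\Theta(x,r)^q\,dx\le Cr^{2n-aq}.\qquad∎$$

## 6. Proof of Theorem 2.2 for $q<Q$

For $x'\in B(x,r)$ we have $\Theta(x,r)\le C\Theta(x',2r)$. Averaging over $x'$ and using Fubini's theorem and (3.4), we obtain for $r\le1/8$
$$\int_{B_{3/8}}\Theta(x,r)^{Q-1}\,d\mu\le Cr^{-2}\int_{B_{1/2}}\Theta(x',2r)^Q\,dx'\le C_\varepsilon r^{-\varepsilon}.\tag{6.1}$$
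Since $Q>2$ and $\mu(B_1)\le1$, the bound $C_\varepsilon r^{-\varepsilon}$ also holds with exponent $1$ in place of $Q-1$.

Let $\xi=(u_{j\bar k})/\sum_ju_{j\bar j}$, which is defined $\mu$-almost everywhere. By (2.1), $|\xi|\le6/5$. Put
$$e(x,r)=r^{2-2n}\int_{B(x,r)}|\xi(y)-\xi(x)|\,d\mu(y)\le C\,\Theta(x,r).$$
This quantity controls the failure of Lelong monotonicity.

**Lemma 6.1.** *For $\mu$-almost every $x\in B_{1/4}$,*
$$\Theta^*(x):=\sup_{r\le1/32}\Theta(x,r)\le C+C\int_0^{1/16}e(x,t)\,\frac{dt}t.$$

*Proof.* Choose unitary coordinates centered at $x$ in which $\xi(x)$ is diagonal, with entries $\xi_1\ge\dots\ge\xi_n$. Since $|\xi|\le6/5$, we have $\xi_j\le9/10$ for $j\ge2$.

Let $\psi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1,\infty)$. Put
$$\Phi(t)=t^{2-2n}\int\psi(|z|^2/t^2)\,d\mu,\qquad f_j=z_j\,\psi(|z|^2/t^2).$$
Differentiating, and dropping the nonnegative term $-2|z_1|^2t^{-2}\psi'$ from the integrand, we get
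$$t\Phi'(t)\ge-2t^{2-2n}\sum_{j\ge2}\int\partial_jf_j\,d\mu.$$
Two integrations by parts give $\int\partial_jf_j\,u_{k\bar k}\,dx=\int\partial_kf_j\,u_{j\bar k}\,dx$. Summing over $k$, we find
$$(1-\xi_j)\int\partial_jf_j\,d\mu=\sum_k\int\partial_kf_j\,\big(\xi_{j\bar k}-\xi_{j\bar k}(x)\big)\,d\mu.$$
Since $|\partial_kf_j|\le C$, it follows that $t\Phi'(t)\ge-Ce(x,t)$. Integrate from $2r$ to $1/16$, and use $\Theta(x,r)\le C\Phi(2r)$ and $\Phi(1/16)\le C$. ∎

**Lemma 6.2.** *For $r\le1/16$, we have $\int_{B_{1/4}}e(x,r)\,d\mu\le C_\varepsilon r^{1/2-\varepsilon}$.*

*Proof.* Take $0\le\zeta\in C_c^\infty(B_{3/8})$ equal to $1$ on $B_{1/4}$. For $t\le1/8$ put $F(t)=\int\zeta\,dd^cu\wedge dd^cu_t\wedge\omega^{n-2}$. Integration by parts, (2.1), (2.2) and (6.1) give
$$|F(t/2)-F(t)|=\Big|\int(u_{t/2}-u_t)\,dd^cu\wedge dd^c(\zeta\omega^{n-2})\Big|\le Ct^{-\varepsilon}.$$
Hence $|F(t)|\le Ct^{-\varepsilon}$.

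Suppose $|x-y|\le2r$. Let $A$ and $B$ be the matrices $g(x)^{-1/2}\xi(x)g(x)^{-1/2}$ and $g(x)^{-1/2}\xi(y)g(x)^{-1/2}$, each divided by its trace. For small $\tau$ these traces are comparable to $1$, and $|\xi(x)-\xi(y)|\le C|A-B|$. By Lemma 2.1(a), $|A|\le1$ and $|B|\le1+Cr$. Therefore
$$\operatorname{tr}A\operatorname{tr}B-\operatorname{tr}(AB)\ge\tfrac12|A-B|^2-Cr.$$
Regarding $\xi$ as a $(1,1)$-form, we conclude that
$$\xi(x)\wedge\xi(y)\wedge\omega(x)^{n-2}\ge\big(c\,|\xi(x)-\xi(y)|^2-Cr\big)\,\beta^n.$$
Divide by $\beta^n$, multiply by $r^2\zeta(x)J_{2r}(x-y)$, and integrate against $d\mu(x)\,d\mu(y)$. This gives
$$\begin{aligned}r^{2-2n}\int_{B_{1/4}}\int_{B(x,r)}|\xi(x)-\xi(y)|^2\,d\mu(y)\,d\mu(x)&\le Cr^2|F(2r)|+Cr\int_{B_{3/8}}\Theta(x,2r)\,d\mu\\&\le Cr^{1-\varepsilon}.\end{aligned}$$
The lemma follows from the Cauchy–Schwarz inequality and (6.1). ∎

Let $1\le p<Q-1$. Interpolating between Lemma 6.2 and (6.1), with $\varepsilon$ small, gives
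$$\|e(\cdot,r)\|_{L^p(B_{1/4},\mu)}\le Cr^{c}$$
for some $c>0$ depending on $p$. By Lemma 6.1 and Minkowski's inequality, $\int_{B_{1/4}}(\Theta^*)^p\,d\mu\le C$. Since $\mu(B_1)\le1$, this also holds for $0\le p<1$.

Finally, for $1\le q<Q$ and $r\le1/64$, Fubini's theorem gives
$$\int_{B_{1/8}}\Theta(x,r)^q\,dx\le Cr^2\int_{B_{1/4}}\Theta(y,2r)^{q-1}\,d\mu(y)\le Cr^2.$$
This completes the proof of Theorem 2.2. ∎

## 7. Proof of Theorem A

The statements are local. Near any point, choose coordinates in which a constant multiple of $\omega$ satisfies the admissibility bound on $B_2$. After adding $C|z|^2$, we may assume that $u$ is $m$-sh. Testing against a cutoff function gives $\mu(B_1)\le C$.

Theorem 2.2, Proposition 3.4 and Lemma 2.5(d) apply uniformly to smooth approximants of $u$. The resulting bounds on $\Theta$ pass to $u$ by weak convergence of measures and Fatou's lemma.

Put $w_t=u_{t/2}-u_t$ for dyadic $t\le1/64$. By (2.2), on $B_{1/8}$ we have
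$$|w_t|\le Ct^{-a},\qquad\|D^lw_t\|_{L^q}\le Ct^{\alpha(q)-l}\quad(q\ne Q,\ l=0,1,2).$$
For dyadic $r\le1/64$ we have $u=u_r+\sum_{t\le r}w_t$. The function $u_{1/64}$ is bounded in $C^2(B_{1/8})$.

(1) Fix $q\in(Q,P)$, so that $\alpha(q)=2n/q-a>0$. Summing geometric series gives $|u_r|\le C_1r^{-a}$ and $\|u-u_r\|_{L^q}\le Cr^{2n/q-a}$. By Chebyshev's inequality,
$$|B_{1/8}\cap\{|u|>2C_1r^{-a}\}|\le Cr^{2n}.$$
Since $P=2n/a$, this proves (1).

(2) Fix $q\in(2,Q)$, so that $\alpha(q)=2/q<1$. Then $\|\nabla u_r\|_{L^q}\le Cr^{2/q-1}$. Since $\alpha(1)=2$, we also have $\|\nabla(u-u_r)\|_{L^1}\le Cr$. Hence
$$|B_{1/8}\cap\{|\nabla u|>2/r\}|\le r^q\|\nabla u_r\|_{L^q}^q+r\|\nabla(u-u_r)\|_{L^1}\le Cr^2.$$

(3) For $|h|\le1/16$, the second difference of $w_t$ has $L^q(B_{1/16})$ norm at most $Ct^{\alpha(q)}\min\{1,|h|^2/t^2\}$. Since $0<\alpha(q)<2$, the sum over $t$ is at most $C|h|^{\alpha(q)}$. For $q=Q$, use Proposition 3.4 in place of Theorem 2.2. ∎

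## 8. The critical inequalities

We need a version with torsion of an inequality of Błocki [Bł93].

**Lemma 8.1.** *Let $\omega$ be admissible, and let $\phi\in C^\infty(\overline B_1)$ be $m$-sh with zero boundary values. Then $\int_{B_1}|\phi|^m\le C\int_{B_1}S_m(\phi)$.*

*Proof.* Let $w=|z|^2-1$ and $1\le j\le m$. Then $dd^c(w\,\omega^{n-m+j-1})=\omega^{n-m+j}+O(\tau)$. For small $\tau$, Lemma 2.1(a) gives the first inequality below:
$$\begin{aligned}c\int|\phi|^jS_{m-j}(\phi)&\le\int(-\phi)^j\,(dd^c\phi)^{m-j}\wedge dd^c(w\,\omega^{n-m+j-1})\\&=\int w\,dd^c\big[(-\phi)^j\big]\wedge(dd^c\phi)^{m-j}\wedge\omega^{n-m+j-1}\\&\le C\int|\phi|^{j-1}S_{m-j+1}(\phi).\end{aligned}$$
There are no boundary terms, because $\phi=w=0$ on $\partial B_1$. The last step uses $-1\le w\le0$ and $dd^c[(-\phi)^j]\ge-j(-\phi)^{j-1}dd^c\phi$. Chaining these inequalities for $j=m,\dots,1$ proves the lemma. ∎

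**Proof of Theorem B.** Let $\omega$ be admissible, and let $K\subset B_{1/2}$ be compact with $|K|>0$. Choose a smooth $f>0$ on $\overline B_1$ with $f\ge1$ on $K$ and $\int f\le2|K|$. Solve $S_m(\phi)=f$ with zero boundary values.

By Lemma 8.1, $\|\phi\|_{L^1}\le C|K|^{1/m}$. Theorem A(1), with $\chi=0$, then gives
$$|K\cap\{\phi\le-t\}|\le C|K|^{P/m}\,t^{-P}.$$
Since $1/m-1/P=1/n$, the right side is at most $|K|/2$ for $t=C'|K|^{1/n}$ with $C'$ large. Testing the capacity with $\max\{\phi/t,-1\}$ yields
$$c_m(K,B_1)\ge c\,t^{-m}|K|\ge c\,|K|^{1-m/n}.$$
By inner regularity of Lebesgue measure, this extends to Borel subsets of $B_{1/2}$.

For a bounded domain in $\mathbb C^n$, the claimed inequality is invariant under dilations. So we may assume $\Omega\subset B_{1/2}$, and then $c_m(E,\Omega)\ge c_m(E,B_1)$.

For compact $X$, take a finite cover by coordinate balls $B_{1/2}$ as above. The sum of the corresponding local capacities is comparable to $\operatorname{cap}_m$ by [KN25, Lemma 5.1], and the result follows. ∎

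**Proof of Corollary C.** We follow Maz'ya's classical argument. Put $V(s)=|\{u<-s\}|$. The comparison principle gives the standard inequality
$$t^m\,c_m(\{u<-s-t\},\Omega)\le\nu(\{u<-s\})\qquad(s\ge0,\ t>0);$$
see [DK14, §2]. By Theorem B,
$$t^m\,V(s+t)^{1-m/n}\le C\,\nu(\{u<-s\}).\tag{8.1}$$

(1) Take $s=t$ and integrate over $t$. This gives
$$\int_0^\infty t^m\,V(t)^{1-m/n}\,dt\le C\int_\Omega(-u)\,d\nu.$$
The left side is a constant multiple of $\|u\|_{L^{p^*,m+1}}^{m+1}$. Since $m+1<p^*$, it controls $\|u\|_{L^{p^*}}^{m+1}$.

(2) Let $f^*$ be the decreasing rearrangement of $f$, and put $f^{**}(v)=v^{-1}\int_0^vf^*$. Put $v_j=2^{-j}|\Omega|$ and $s_j=\inf\{s\ge0:V(s)\le v_j\}$. Then $s_0=0$ and $s_j\to\|u\|_\infty$. By (8.1),
$$(s_{j+1}-s_j)^m\le C\,v_j^{m/n}f^{**}(v_j).$$
Summing over $j$, we obtain
$$\|u\|_\infty\le C\int_0^{|\Omega|}\big(v^{m/n}f^{**}(v)\big)^{1/m}\,\frac{dv}v\le C\|f\|_{L^{n/m,1/m}}^{1/m}.\qquad∎$$

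## References

- [ÅC20] P. Åhag, R. Czyż, *Poincaré- and Sobolev-type inequalities for complex $m$-Hessian equations*, arXiv:1908.10135.
- [ÅC24] P. Åhag, R. Czyż, *Continuity of solutions to complex Hessian equations via the Dinew–Kołodziej estimate*, arXiv:2409.16848.
- [Bł93] Z. Błocki, *Estimates for the complex Monge–Ampère operator*, Bull. Polish Acad. Sci. Math. 41 (1993).
- [Bł05] Z. Błocki, *Weak solutions to the complex Hessian equation*, Ann. Inst. Fourier 55 (2005), 1735–1756.
- [CP22] T. Collins, S. Picard, *The Dirichlet problem for the $k$-Hessian equation on a complex manifold*, Amer. J. Math. 144 (2022), 1641–1680.
- [DK14] S. Dinew, S. Kołodziej, *A priori estimates for complex Hessian equations*, Anal. PDE 7 (2014), 227–244.
- [Fa25] Y. Fang, *Integrability of $(\omega,m)$-subharmonic functions on compact Hermitian manifolds*, arXiv:2503.19678.
- [Gå59] L. Gårding, *An inequality for hyperbolic polynomials*, J. Math. Mech. 8 (1959), 957–965.
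- [GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer.
- [GN18] D. Gu, N. C. Nguyen, *The Dirichlet problem for a complex Hessian equation on compact Hermitian manifolds with boundary*, Ann. Sc. Norm. Super. Pisa 18 (2018), 1189–1248.
- [KN16] S. Kołodziej, N. C. Nguyen, *Weak solutions of complex Hessian equations on compact Hermitian manifolds*, Compos. Math. 152 (2016), 2221–2248.
- [KN25] S. Kołodziej, N. C. Nguyen, *Polar sets for $m$-subharmonic functions on compact Hermitian manifolds*, arXiv:2511.01159.
- [La02] D. Labutin, *Potential estimates for a class of fully nonlinear elliptic equations*, Duke Math. J. 111 (2002), 1–49.
- [PSWZ26] K. Pang, H. Sun, Z. Wang, X. Zhou, *Optimal integrability of $m$-subharmonic functions and complex Hessian equations*, arXiv:2612.11316.
- [Re06] J. Renegar, *Hyperbolic programs, and their derivative relaxations*, Found. Comput. Math. 6 (2006), 59–79.
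- [Sa07] O. Savin, *Small perturbation solutions for elliptic equations*, Comm. Partial Differential Equations 32 (2007), 557–578.
- [WZ22] J. Wang, B. Zhou, *Trace inequalities, isocapacitary inequalities and regularity of the complex Hessian equations*, arXiv:2201.02061.
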